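\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\lambda}\newcommand{\ka}{\kappa}\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}\newcommand{\pa}{\partial}
\newcommand{\cN}{\mathcal N}\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}\newcommand{\cE}{\mathcal E}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\be}{\begin{equation}}\newcommand{\ee}{\end{equation}}

\title[Soliton resolution for KP-II on the cylinder]{Soliton resolution and the $L^2$-stability of multi-solitons for the KP-II equation on the cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

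\begin{document}
\begin{abstract}
Every solution of the KP-II equation on $\R\times\T$ with real $L^2$ data is shown to split, for large times, into a possibly infinite sum of KdV solitons and a remainder which disperses. No smallness, regularity, decay or spectral condition is assumed. We also prove that the $N$-solitons of KdV are orbitally and asymptotically stable under periodic transverse perturbations, as conjectured by Alejo, Mu\~noz and Vega. The main tool is a Weyl theory for the heat operator, in which Sturm's theorem on zeros takes the place of self-adjointness.
\end{abstract}
\maketitle

\section{Introduction and Main results}

The subject of this paper is the long-time behavior of the real solutions of the Kadomtsev--Petviashvili II (KP-II) equation
\be\label{KP}
u_t+(u_{xx}+3u^2)_x+3\pa_x^{-1}u_{yy}=0
\ee
on the cylinder $X:=\R_x\times\T_y$, $\T=\R/2\pi\Z$. The equation was introduced to decide whether the solitary waves of the Korteweg--de Vries (KdV) equation survive weak transverse effects.

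Molinet, Saut and Tzvetkov \cite{MST} proved that \eqref{KP} is globally well-posed in $H^s(X)$ for all $s\ge0$, and that the \emph{mass} $\|u(t)\|^2$ is conserved. Throughout, $\|\cdot\|$ is the norm of $L^2(X)$. The Hamiltonian is indefinite and gives no control of the solution.

Solutions independent of $y$ solve KdV. Among them are the \emph{solitons}
\[
Q_\ka(x-4\ka^2t),\qquad Q_\ka(x):=\frac{2\ka^2}{\cosh^2(\ka x)},\qquad \|Q_\ka\|^2=\frac{32\pi}3\ka^3,
\]
and the \emph{$N$-solitons}. For given $\ka_1>\dots>\ka_N>0$, the profiles of the latter form the set
\[
\cM(\ka_1,\dots,\ka_N):=\Big\{2\pa_x^2\log\det\Big(\delta_{ij}+\frac{e^{-\ka_i(x-a_i)-\ka_j(x-a_j)}}{\ka_i+\ka_j}\Big):\ a\in\R^N\Big\}.
\]

For KdV, the stability of $N$-solitons is due to Maddocks and Sachs in $H^N$ \cite{MS}, to Martel, Merle and Tsai in $H^1$ \cite{MMT}, to Alejo, Mu\~noz and Vega in $L^2$ \cite{AMV}, and to Killip and Vi\c san in $H^{-1}$ \cite{KV}. For \eqref{KP}, Mizumachi and Tzvetkov \cite{MT} proved that one soliton is orbitally and asymptotically stable in $L^2(X)$, by the Miura transform method of Merle and Vega \cite{MV}. The extension to $N$-solitons was proposed in the final remarks of \cite{AMV}, and to our knowledge it has remained open. On the plane, the stability of line solitons is studied in \cite{Mi,Po}, and scattering in \cite{HHK,Ch}.

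Behind these stability questions stands the \emph{soliton resolution} conjecture, according to which every solution eventually separates into solitons and radiation. For integrable equations it is usually proved for data with enough spatial decay; see Eckhaus and Schuur \cite{ES} for KdV, and Gassot, G\'erard and Miller \cite{GGM} for Benjamin--Ono. For the latter equation, Badreddine, Killip and Vi\c san \cite{BKV} have described all $L^2$ solutions on windows moving at constant speed.

For \eqref{KP} there are two obstacles. First, the Lax operator is the heat operator
\[
L_u:=\pa_y-\pa_x^2-u,\qquad\hbox{with domain }H:=\{f:\ f,\,f_y,\,f_{xx}\in L^2(X)\},
\]
which is not self-adjoint. Second, $L^2$ potentials decay too slowly for classical scattering theory, even when they do not depend on $y$.

We prove the conjecture for all data in $L^2(X)$. The solitons are determined by the set
\[
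\Sigma(u):=\{\ka>0:\ \ker(L_u+\ka^2)\ne\{0\}\}.
\]

\begin{thm}[Soliton resolution]\label{T1}
Let $u$ be the solution of \eqref{KP} with real data $u_0\in L^2(X)$. Then $\Sigma(u_0)$ is a sequence $\ka_1>\ka_2>\cdots$ of length $N\in\{0,1,\dots,\infty\}$, and $\sum_j\|Q_{\ka_j}\|^2\le\|u_0\|^2$. There exist $C^1$ functions $x_j$ with $x_j'(t)\to4\ka_j^2$, and a nondecreasing integer-valued function $N(t)\to N$, such that
\[
z(t):=u(t)-\sum_{j\le N(t)}Q_{\ka_j}(\cdot-x_j(t))
\]
has the following properties as $t\to+\infty$.
\begin{enumerate}
\item \emph{Dispersion on the whole cylinder.}
\be\label{D}
\|(1-\Delta)^{-1}z(t)\|_{L^\infty(X)}\to0,\qquad
\sup_{a\in\R}\int_t^{t+1}\|z(s)\|^2_{L^2(|x-a|<1)}\,ds\to0.
\ee
\item \emph{Strong convergence on the right.} For every $\ep>0$,
\be\label{Ri}
\|z(t)\|_{L^2(x>\ep t)}\to0.
\ee
\item \emph{Splitting of the mass.} $\|z(t)\|^2\to\|u_0\|^2-\sum_j\|Q_{\ka_j}\|^2$.
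\end{enumerate}
\end{thm}

\noindent{\bf Remarks.}

\noindent 1. The first limit in \eqref{D} says that $z(t,\cdot+a(t))\wto0$ in $L^2(X)$ for \emph{every} path $a(t)$. Here and below, translations act on $x$ only. By (3), convergence in the norm of $L^2(X)$ fails in general.

\noindent 2. The solitons that emerge do not depend on $y$, however large the transverse variation of $u_0$ is. Scaling gives the result for any period, and the symmetry $(t,x)\mapsto(-t,-x)$ gives it for $t\to-\infty$.

\medskip

The second theorem answers the question raised in \cite{AMV}. It is uniform in the positions of the solitons.

\begin{thm}[$L^2$-stability of the $N$-soliton]\label{T2}
Let $\ka_1^0>\dots>\ka_N^0>0$ and $\cM=\cM(\ka_1^0,\dots,\ka_N^0)$. For every $\ep>0$ there is $\delta>0$ such that each solution of \eqref{KP} with $\operatorname{dist}_{L^2(X)}(u_0,\cM)<\delta$ satisfies:
\begin{enumerate}
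\item \emph{Stability.} $\operatorname{dist}_{L^2(X)}(u(t),\cM)<\ep$ for all $t\in\R$.
\item \emph{Asymptotic stability.} There are $\ka_j$ with $|\ka_j-\ka_j^0|<\ep$, and $C^1$ functions $x_j$ with $x_j'(t)\to4\ka_j^2$, such that
\[
\lim_{t\to+\infty}\Big\|u(t)-\sum_{j=1}^NQ_{\ka_j}(\cdot-x_j(t))\Big\|_{L^2(x>\ep t)}=0.
\]
\end{enumerate}
\end{thm}

\subsection*{Idea of the proofs}
The argument is built on the solutions of
\be\label{He}
\psi_y=\psi_{xx}+u\psi\quad\hbox{in }\R^2,\qquad e^{-Ey}\psi\ \hbox{ $2\pi$-periodic in }y,
\ee
which we call \emph{Floquet solutions} with exponent $E\in\C$.

\medskip\noindent 1. \emph{The Floquet spectrum.} The eigenvalues are simple by total positivity, in the manner of Gantmacher--Krein and Karlin--McGregor \cite{KMc}. A volume estimate of the kind used by Lieb \cite{Li} gives a sharp Lieb--Thirring inequality, whose optimizers are the multi-solitons (Section \ref{S2}). Orbital stability then follows from the variational scheme of \cite{KV}.

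\medskip\noindent 2. \emph{Weyl solutions.} The function $v=\psi_x/\psi$ inverts the Miura--Gardner transform, now with a complex parameter. Our main observation is that Sturm's theorem forces $\im v>0$ for a suitable $\psi$. Thus $v$ is a Herglotz function of $E$ away from the lines $2\im E\in\Z$, and Schwarz's lemma gives bounds for potentials of any size. Across each line, the problem reduces to holomorphic $2\times2$ transfer matrices (Section \ref{S3}). Related non-singularity results for the heat operator are due to Krichever on the torus \cite{Kr} and to Grinevich on the plane \cite{Gr}. We also need a Szeg\H o condition, modeled on \cite{DK,KS}.

\medskip\noindent 3. \emph{Limit profiles.} Every weak limit of $u(t_n,\cdot+a_n)$ with $t_n\to\infty$ is reflectionless and has at most one eigenvalue, so it is zero or a soliton (Section \ref{S4}). The model here is Remling's theorem on spatial shifts of Schr\"odinger operators \cite{R1}. Kotani \cite{Ko} obtained a version for the KdV flow with special data, and a general one for time flows is suggested in \cite{R2}.

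\medskip\noindent 4. \emph{Conclusion.} Each eigenvalue carries exactly one soliton. The localized mass identity, used as in \cite{MMT,BM}, upgrades the convergence (Section \ref{S5}).

\section{The Floquet spectrum}\label{S2}

All potentials are real. We call a solution of \eqref{KP} \emph{smooth} if $\hat u_0(\xi,\eta)$ has compact support disjoint from $\{\xi=0\}$. By \cite{MST} and Duhamel's formula, $u$, $u_t$ and $U:=\pa_x^{-1}u_y$ then belong to $C(\R;H^\infty(X))$. Every solution is a limit of smooth ones in $L^2(X)$, locally uniformly in time. For smooth solutions we have the Lax equation
\be\label{Lax}
[\pa_t-B,L_u]=0,\qquad B:=-4\pa_x^3-6u\pa_x-3u_x-3U.
\ee

We recall that $\|f\|_\infty\le\ep\|f\|_H+C_\ep\|f\|$ for every $\ep>0$. On bounded subsets of $H$, $f$ is precompact in $C_{loc}$ and $f_x$ is precompact in $L^4_{loc}$. If $\re E>0$, the operator $u(L_0+E)^{-1}$ has Hilbert--Schmidt norm $C(E)\|u\|$. Hence the spectrum of $-L_u$ in $\{\re E>0\}$ consists of isolated eigenvalues of finite multiplicity, which depend continuously on $u\in L^2(X)$.

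If $u$ is independent of $y$, then $L_u$ is normal, and $\ka\in\Sigma(u)$ exactly when $\ka^2$ is an eigenvalue of $\pa_x^2+u$. In particular $\Sigma(Q_\ka)=\{\ka\}$.

\begin{prop}\label{Sp}
Let $u\in L^2(X)$.
\begin{enumerate}
\item The eigenvalues of $-L_u$ in $\{\re E>0\}$ are the points of $\ka^2+i\Z$, $\ka\in\Sigma(u)$. They are algebraically simple.
\item If $\ka_1>\dots>\ka_n$ belong to $\Sigma(u)$, then $\sum_{j\le n}\|Q_{\ka_j}\|^2\le\|u\|^2$. Equality holds if and only if $u\in\cM(\ka_1,\dots,\ka_n)$.
\item The set $\Sigma(u(t))$ is constant along the flow of \eqref{KP}.
\end{enumerate}
\end{prop}

\begin{proof}
1. Let $M_u$ be the propagator of $\psi_y=\psi_{xx}+u\psi$ on $L^2(\R)$, from $y=0$ to $y=2\pi$. The energy estimate, with the embedding $L^\infty_yL^2_x\cap L^2_yH^1_x\subset L^4$, shows that $M_u$ is bounded and norm-continuous in $u\in L^2(X)$. The difference $M_u-M_0$ is compact for $u\in C_c^\infty$, hence for all $u$. So the spectrum of $M_u$ in $\{|z|>1\}$ consists of eigenvalues $|z_1|\ge|z_2|\ge\cdots$, listed with algebraic multiplicity.

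Identify $\bigwedge^kL^2(\R)$ with $L^2(\{x_1<\dots<x_k\})$. For $u\in C_c^\infty$, $\bigwedge^kM_u$ is the Dirichlet heat propagator with potential $\sum_iu(x_i,y)$. The Feynman--Kac formula and the Cauchy--Schwarz inequality give, for nonzero $F,G\ge0$,
\[
\textstyle\langle F,\bigwedge^kM_uG\rangle\,\langle F,\bigwedge^kM_{-u}G\rangle\ge\langle F,\bigwedge^kM_0G\rangle^2>0.
\]
By continuity, $\bigwedge^kM_u$ is positivity improving for every $u\in L^2(X)$.

Suppose $z_k$ exists. Splitting off the spectral subspace of $M_u$ for $\{|z|\ge|z_k|\}$, we see that $\bigwedge^kM_u$ has spectral radius $|z_1\cdots z_k|$, and that its essential spectral radius is smaller. By the Perron--Frobenius theorem \cite[Ch.~V]{Sc}, the spectral radius is an algebraically simple eigenvalue and the only eigenvalue of that modulus. Therefore $z_1>z_2>\dots>1$.

Finally, let $A$ be the restriction of $-L_u$ to its generalized eigenspace at $E$. For $f$ in this space, $(e^{yA}f)(x,y)$ solves the heat equation. So $f\mapsto f(\cdot,0)$ intertwines $e^{2\pi A}$ with $M_u$. This map is injective, since a polynomial in $y$ with periodic coefficients vanishes for $y>0$ only if its coefficients vanish. This proves (1).

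\smallskip
2. Let $\psi_j=e^{\ka_j^2y}f_j$, where the $f_j$ are real eigenfunctions. The multipliers are distinct, so the $\psi_j(\cdot,y)$ are linearly independent for each $y$. Let $\Gamma_k(y)$ be the Gram determinant of the first $k$ of them, and $P_k(y)$ the orthogonal projection of $L^2(\R)$ onto their span. Let $\mu_1(y)\ge\mu_2(y)\ge\cdots$ be the positive eigenvalues of $\pa_x^2+u(\cdot,y)$, completed by zeros. For almost every $y$,
\[
\tfrac12(\log\Gamma_k)'=\operatorname{tr}P_k(\pa_x^2+u)P_k\le\mu_1+\dots+\mu_k.
\]
Integration over a period gives $\sum_{j\le k}\ka_j^2\le\frac1{2\pi}\int_\T\sum_{j\le k}\mu_j$. Multiply by $\ka_k-\ka_{k+1}$, with $\ka_{n+1}:=0$, and add:
\[
\sum_{j\le n}\ka_j^3\le\frac1{2\pi}\int_\T\sum_{j\le n}\ka_j\mu_j
\le\Big(\sum_{j\le n}\ka_j^3\Big)^{1/3}\Big(\frac1{2\pi}\int_\T\sum_{j\le n}\mu_j^{3/2}\Big)^{2/3}.
\]
The inequality in (2) now follows from the sharp one-dimensional Lieb--Thirring bound $\sum_{j\le n}\mu_j^{3/2}\le\frac3{16}\int_\R u^2dx$. The nonzero optimizers of this bound are exactly the $m$-solitons with $m\le n$; see \cite{FGL}.

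If equality holds in (2), then for almost every $y$ we have $\mu_j(y)=\ka_j^2$, and $\psi_1(\cdot,y)$ is a ground state. So $f_1$ is independent of $y$ and has no zeros. Hence $u=\ka_1^2-f_1''/f_1$ is a one-dimensional optimizer.

\smallskip
3. For a smooth solution, energy estimates show that $f_t=Bf$ is well-posed in $H^\infty(X)$ in both time directions. Eigenfunctions belong to $H^\infty(X)$, and by \eqref{Lax} this flow preserves them. The general case follows from the continuity of the eigenvalues.
\end{proof}

\begin{lem}\label{CC}
Let $u_n$ be bounded in $L^2(X)$, and let $E_n\to E$ with $\re E>0$. Suppose that $\|f_n\|=1$ and $\|(L_{u_n}+E_n)f_n\|\to0$. Then there are $a_n\in\R$ such that, along a subsequence, $u_n(\cdot+a_n)\wto\phi$ and $E$ is an eigenvalue of $-L_\phi$.
\end{lem}

\begin{proof}
The sequence $f_n$ is bounded in $H$. If $\|f_n\|_\infty\to0$, then $(L_0+E_n)f_n\to0$, which is impossible. So $|f_n(a_n,y_n)|\ge c>0$ along a subsequence. A further subsequence of $f_n(\cdot+a_n)$ converges locally uniformly to some $f\ne0$ in $H$, and $(L_\phi+E)f=0$.
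\end{proof}

\section{Weyl solutions}\label{S3}

We write $P=(x,y)$. A \emph{root} of $E$ is a number $\nu$ with $\nu^2-E\in i\Z$. For $u=0$, the elementary solutions of \eqref{He} are $e_\nu:=e^{\nu x+\nu^2y}$. If $0$ is a root, it is double, with solutions $1$ and $x$.

A real number $\si$ is \emph{admissible} if it is not the real part of a root. In that case, convolution over $X$ with
\be\label{G}
G_\si:=\frac1{4\pi}\Big(1_{x<0}\sum_{\re\nu>\si}\frac{e_\nu}\nu-1_{x>0}\sum_{\re\nu<\si}\frac{e_\nu}\nu\Big)
\ee
inverts $\pa_y-\pa_x^2$ on functions with the periodicity in \eqref{He}. At a double root, the terms $\pm\nu$ are replaced by their limit. The function $g_\si:=e^{-\si x-Ey}G_\si\in L^2(X)$ is holomorphic in $E$ as long as $\si$ is admissible, and
\be\label{g}
\|g_\si\|^2\le C\sum_\nu|\nu|^{-2}\,|\re\nu-\si|^{-1}.
\ee

For $k\in\Z$, set
\[
\ell_k:=\{\im E=\tfrac k2\},\quad S_k:=\{\tfrac k2<\im E<\tfrac{k+1}2\},\quad S:=\bigcup_kS_k,\quad d=d(E):=\operatorname{dist}(E,\C\setminus S).
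\]
For $E\notin[0,\infty)$, let $\la=\la(E)$ be the square root of $E$ in the upper half-plane $\C_+$. Among the roots of $E$, $|\re\nu|$ is a strictly increasing function of $|\im\nu^2|$. So for $E\in S$ the roots are non-real and have distinct real parts.

When $k$ is fixed and $F$ is one of the quantities $\la,\psi,\theta,v,a$ below, we put
\[
F_1(E):=F(E),\qquad F_2(E):=\overline{F(\bar E+ik)},\qquad E\in S_k\cup S_{k-1}.
\]
Both $\la_1$ and $\la_2$ are roots of $E$, and $\re\la_2<\re\la_1$ in $S_k$. Boundary values on $\ell_k$ are always taken from $S_k$.

A \emph{Herglotz function} is a holomorphic function with nonnegative imaginary part. We use two classical facts.
\begin{itemize}
\item[(F1)] \emph{Schwarz--Pick.} Let $f$ be Herglotz on $S_k$, and fix $E_*\in S_k$. For $E$ in a bounded set, $|f(E)|\le C|f(E_*)|/d$ and $\im f(E)\ge d\,\im f(E_*)/C$.
\item[(F2)] \emph{Levinson--Sj\"oberg--Domar} \cite{Do}. The subharmonic functions on a disc which are at most $C\operatorname{dist}(\cdot,\ell)^{-m}$, for a given line $\ell$, are locally uniformly bounded above. In particular, holomorphic functions bounded by $\exp(Cd^{-m})$ form a normal family.
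\end{itemize}

\subsection{Compactly supported potentials}
A \emph{multiple zero} of a real solution $h$ of $h_y=h_{xx}+uh$ is a point where $h=h_x=0$. We need Sturm's theorem in the form given by Angenent \cite{An}. Let $u$ be smooth, and suppose that $h\ne0$ on the sides $x=a$ and $x=b$ of a rectangle. Then the number of zeros of $h(\cdot,y)$ in $[a,b]$ is finite after the initial time and nonincreasing. It drops strictly across each $y$ at which there is a multiple zero.

For admissible $\si\le\si'$, let $\cN(\si,\si')$ be the space of Floquet solutions which are $O(e^{\si x})$ as $x\to-\infty$ and $O(e^{\si'x})$ as $x\to+\infty$. Put $\omega(\nu):=2\re\nu\,|\im\nu|$.

\begin{lem}\label{St}
Let $u\in C_c^\infty(X)$.
\begin{enumerate}
\item $\cN(\si,\si)=\{0\}$, unless there is a real root larger than $|\si|$.
\item Suppose that $\omega$ takes exactly one value on the roots with $\si<\re\nu<\si'$. If $\psi\in\cN(\si,\si')$ and $\re\psi\not\equiv0$, then $\re\psi$ has no multiple zero.
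\end{enumerate}
\end{lem}

\begin{proof}
1. Let $\psi\in\cN(\si,\si')$ and $h=\re\psi\not\equiv0$. On each side of the support of $u$, a Fourier expansion in $y$ writes $\psi$ as a convergent series in the $e_\nu$. By unique continuation in $x$ \cite{Mz}, $h$ vanishes identically on neither side. So there are roots $\nu_\pm$, with $\re\nu_+<\si'$ and $\re\nu_->\si$, such that
\[
h=\re(c_\pm e_{\nu_\pm})+o(|e_{\nu_\pm}|)\qquad\hbox{as }x\to\pm\infty,
\]
with a nonzero leading term. This holds uniformly in $y$ and can be differentiated. If $\nu_\pm=0$, the leading term is affine in $x$.

Fix $R$ large. If $\nu_\pm$ is real, $h$ has no zeros in $\{\pm x\ge R\}$. Otherwise its zeros there are simple, and lie on curves close to the parallel lines where the leading term vanishes. For $0<y<s$, the net number of these curves which cross $x=\pm R$ from right to left is $\omega(\nu_\pm)s/\pi+O(1)$.

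Let $n(y)$ be the number of zeros in $[-R,R]$, and let $m(s)$ be the number of $y\in(0,s)$ at which there is a multiple zero. Apply Sturm's theorem on short $y$-intervals, with sides chosen off the zero curves. We obtain
\be\label{count}
n(s)+m(s)\le n(0)+\big(\omega(\nu_+)-\omega(\nu_-)\big)\frac s\pi+C,\qquad s>0.
\ee

2. On the roots, $\omega(\nu)=2\re\nu\sqrt{(\re\nu)^2-\re E}$. This is strictly increasing in $\re\nu$, except that it vanishes at both real roots when they exist. Under the assumption in (1), $\omega(\nu_+)<\omega(\nu_-)$, which contradicts \eqref{count}.

3. In case (2), $\omega(\nu_+)\le\omega(\nu_-)$, so $m$ is bounded. Suppose that $h$ has a multiple zero. Enclose it in a rectangle such that $h\neq0$ on the sides and the zeros on the top and bottom are simple. The zero number drops from bottom to top. The same is true for any solution $C^1$-close to $h$, which therefore also has a multiple zero in the rectangle. Now
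\[
e^{-2\pi j\re E}h(x,y+2\pi j)=\re\big(e^{2\pi ij\im E}\psi(x,y)\big)
\]
is such a solution for infinitely many integers $j>0$. Thus $m$ is unbounded, a contradiction.
\end{proof}

\begin{prop}\label{Co}
Let $u\in C_c^\infty(X)$.
\begin{enumerate}
\item For $E\in S$ there is a Floquet solution $\psi$, holomorphic in $E$, such that $\psi/e_\la$ tends to $1$ as $x\to+\infty$ and to some $a(E)\ne0$ as $x\to-\infty$. It has no zeros, and $\im(\psi_x/\psi)>0$.
\item Fix $k$, and let $\Psi$ be the matrix with columns $(\psi_j,\pa_x\psi_j)^T$, $j=1,2$. Then $\Psi(P')\Psi(P)^{-1}$ extends holomorphically across $\ell_k$, for all $P,P'$.
\end{enumerate}
\end{prop}

\begin{proof}
The operator $G_\si u$ is compact on the support of $u$, and the kernel of $1-G_\si u$ is $\cN(\si,\si)$. When this kernel is trivial, $1-G_\si u$ maps $\cN(\si,\si')$ bijectively onto the span of the $e_\nu$ with $\si<\re\nu<\si'$.

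1. Choose $\si,\si'$ so that $\la$ is the only such root, and put $\psi:=(1-G_\si u)^{-1}e_\la$. By \eqref{G}, the limits exist, and
\be\label{a}
a=1+\frac1{4\pi\la}\int_X\frac{u\psi}{e_\la}.
\ee
Moreover $a\ne0$, since $\cN(\si',\si')=\{0\}$. By Lemma \ref{St}, $\re(c\psi)$ has no multiple zero for any $c\ne0$. Hence $\im(\bar\psi\psi_x)$ never vanishes. It is positive for large $x$, and so it is positive everywhere.

2. At $E_0\in\ell_k$, the limits of $\la_1,\la_2$ are either complex conjugate, or equal to $\pm\sqrt{E_0}$ with $E_0\ge0$. In both cases $\omega(\la_1)=\omega(\la_2)$. Choose $\si_0$ just below and $\si_2$ just above their real parts. For $E$ in a small disc around $E_0$, these numbers enclose no other root and satisfy the assumption of Lemma \ref{St}(1). So $\cN(\si_0,\si_2)$ is two-dimensional and has a basis holomorphic in the disc.

The Wronskian of this basis vanishes at no point $P$. Off $\ell_k$, this holds because $\psi_1,\psi_2$ belong to the space and their logarithmic derivatives lie in opposite half-planes. On $\ell_k$, the space has a real basis and Lemma \ref{St}(2) applies. Since $\Psi(P')\Psi(P)^{-1}$ does not depend on the basis, (2) follows.
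\end{proof}

\subsection{Square integrable potentials}
For general $u$ we cannot normalize $\psi$ at infinity, so we work with the increments of $\log\psi$.

\begin{prop}\label{We}
To each $u\in L^2(X)$ and $E\in S$ one can associate a continuous function $\theta$ on $\R^2$, defined up to a constant and equal to $\log\psi$ if $u\in C_c^\infty$, with the following properties. The function $\theta-\la x-Ey$ is periodic, $v:=\theta_x$ belongs to $L^4_{loc}$, and
\be\label{Ric}
\theta_y=v_x+v^2+u.
\ee
\begin{enumerate}
\item The increments of $\theta$, and $v$, are holomorphic in $E$. For almost every $P$, $v(P;\cdot)$ maps $S$ into $\C_+$. If $\|u\|$ and $E$ are bounded, then
\[
\sup_a\|v\|_{L^4(|x-a|<1)}\le Cd^{-1},\qquad\sup_{|P-P'|\le1}|\theta(P')-\theta(P)|\le Cd^{-2}.
\]
\item If $u_n\wto u$, the increments of $\theta$ converge locally uniformly, and $v$ converges in $L^4_{loc}$. Both limits are locally uniform in $E\in S$. Along a subsequence, $v(P;\cdot)$ converges locally uniformly for almost every $P$.
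\item As $\re E\to-\infty$ with $\im E$ fixed, the increments of $\theta-\la x-Ey$ tend to $0$, and $v/\la\to1$ in $L^2_{loc}$.
\end{enumerate}
\end{prop}

\begin{proof}
1. \emph{The perturbative region.} Let $\|u\|\le A$ and $E=-r+i\beta$, with $\beta$ in a compact subset of $\R\setminus\frac12\Z$. In Appendix \ref{App} we show that, for $\delta=cr^{-1/2}$ and $\si_\pm=\re\la\pm\delta$, the only root with $\si_-\le\re\nu\le\si_+$ is $\la$, and
\be\label{small}
\ep:=A\,(\|g_{\si_+}\|+\|g_{\si_-}\|)\to0\qquad\hbox{as }r\to\infty.
\ee
Let $Y$ be the space of continuous functions with the periodicity in \eqref{He} and finite norm $\sup|\psi/e_\la|e^{-\delta|x|}$. By the Cauchy--Schwarz inequality, the operator
\[
\Gamma\psi:=G_{\si_+}(1_{x>0}u\psi)+G_{\si_-}(1_{x<0}u\psi)
\]
has norm at most $\ep$ on $Y$. If $\psi\in Y$ solves \eqref{He}, then $\psi-\Gamma\psi$ is a free solution in $Y$, hence a multiple of $e_\la$. For large $r$, the solutions in $Y$ are therefore the multiples of $\psi=(1-\Gamma)^{-1}e_\la$. If $u\in C_c^\infty$, the solution of Proposition \ref{Co} is one of them.

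Put $m=\psi/e_\la$, so that $|m-1|\le2\ep e^{\delta|x|}$. As a set, $Y$ is invariant under translations. Centering the construction at other points, we see that $m$ has no zeros, and that $|m(P')/m(P)-1|\le C\ep$ for $|x-x'|\le1$.

Interior estimates for $m_y-m_{xx}-2\la m_x=um$ bound $m/m(P)$ in the norm of $H$ near $P$. Testing this equation with a cutoff of $\bar m-1$ gives $\|m_x\|_{L^2(|x|<1)}\le C(1+\ep|\la|)$. With $\theta=\log\psi$, we obtain (3), and the bounds in (1) for $E$ in this region. Local compactness and uniqueness in $Y$ give the convergence in (2) there.

\smallskip
2. \emph{Continuation.} Let $u\in C_c^\infty$ with $\|u\|\le A$, and fix $E_*\in S_k$ in the perturbative region. By Proposition \ref{Co}, $v(P;\cdot)$ is Herglotz, and so is $\theta(x',y)-\theta(x,y)$ for $x<x'$. Thus (F1) gives the bound $C/d$ for $v$ and for the horizontal increments of $\theta$. For the vertical increments, integrate \eqref{Ric} against $\zeta\in C_c^\infty(\R)$ with $\int\zeta=1$:
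\be\label{av}
\frac d{dy}\int\zeta\theta\,dx=\int\big(\zeta(v^2+u)-\zeta'v\big)\,dx.
\ee
This gives the bound $Cd^{-2}$.

Now approximate $u\in L^2(X)$ by test functions. By Step 1 and Vitali's theorem, $v$ and the increments of $\theta$ converge on all of $S$. This defines them, with the same bounds. Vitali's theorem also gives (2). The last assertion of (2) follows from convergence in $L^4_{loc}(X\times S)$ and Cauchy's estimates. In particular $v(P;\cdot)$ is Herglotz for almost every $P$. By (3) it is constant on no strip, so it takes values in $\C_+$.
\end{proof}

From now on $\psi=e^\theta$ and $V_j:=(1,v_j)^T$, so that the columns of $\Psi$ are $e^{\theta_j}V_j$.

\subsection{Time evolution}
Let $u(t)$ be an $L^2$ solution of \eqref{KP}. We fix the time dependence of the free constant in $\theta(t,P)$ by requiring, for one $\zeta$ as in \eqref{av}, that
\be\label{J}
\frac d{dt}\int_X\zeta\theta=\int_X\big(-4\zeta v^3-6\zeta uv+6\zeta'v^2+3\zeta'u-4\zeta''v\big).
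\ee

\begin{prop}\label{Ti}\leavevmode
\begin{enumerate}
\item Fix $P_0$, and let $t\ge0$, $0\le y\le2\pi$. For bounded $E$, $|\theta(t,P)-\theta(0,P_0)|\le C(1+t+|x|)d^{-3}$. As $t+|x|\to\infty$,
\[
\theta(t,P)-\theta(0,P_0)=\la x-4\la^3t+o(t+|x|),
\]
locally uniformly in $E\in S$.
\item Given $t$ and $k$, there is a set of full measure such that, for $P,P_0$ in this set, the \emph{transfer matrix} $T=\Psi(t,P)\Psi(0,P_0)^{-1}$ and its inverse extend holomorphically across $\ell_k$. They are real on $\ell_k$.
\end{enumerate}
\end{prop}

\begin{proof}
1. Let $u$ be smooth and let $E$ be in the perturbative region. Then $\psi=(1-\Gamma)^{-1}e_\la$ is $C^1$ in $t$ with values in $Y$, and its spatial derivatives lie in $Y$ by interior regularity. By \eqref{Lax}, $(\pa_t-B)\psi$ is a solution in $Y$, hence a multiple of $\psi$. After multiplying $\psi$ by a function of $t$, we get $\psi_t=B\psi$, that is,
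\[
\theta_t=-4(v_{xx}+3vv_x+v^3)-6uv-3u_x-3U.
\]
Since $\int_\T U\,dy=0$, this implies \eqref{J} for \emph{every} $\zeta$. By analytic continuation, $\psi_t=B\psi$ and \eqref{J} hold for all $E\in S$. By approximation, \eqref{J} holds for every $\zeta$ and every $L^2$ solution.

\smallskip
2. The bound in (1) follows from \eqref{J} and Proposition \ref{We}(1). Next, given $\ep>0$, the number of integers $a$ with $\|v-\la\|_{L^4(|x-a|<1)}>\ep$ is bounded uniformly for $\|u\|\le A$. Otherwise we could choose translates centered at such integers which tend weakly to zero, contrary to Proposition \ref{We}(2).

It follows that $\theta(t,P)-\theta(t,0)=\la x+o(|x|)$, uniformly in $t$. It also follows that, for $\zeta_R=\zeta(\cdot/R)/R$, the right side of \eqref{J} tends to $-8\pi\la^3$ as $R\to\infty$, uniformly in $t$. Since $\int_X\zeta_R\theta=2\pi\theta(t,0)+O(R)$, this proves (1).

\smallskip
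3. By definition $T(\bar E+ik)=\overline{T(E)}$, so an extension is real on $\ell_k$. By (1) and (F1), $|T^{\pm1}|\le\exp(Cd^{-3})$. The constant is uniform as long as the values of $v$ at the two points, for one fixed $E$ in each adjacent strip, stay in a compact subset of $\C_+$. By (F2), the extension property therefore passes to limits in which these values converge in $\C_+$. In view of Proposition \ref{We}(2), it suffices to treat smooth solutions.

Let $u$ be smooth. The function $b=\im v\ge0$ is periodic and solves $b_y=b_{xx}+2(b\re v)_x$, so it is positive everywhere. Cut off $u(t)$ at large $|x|$. The corresponding normalized solutions $\psi$ converge in $C^\infty_{loc}$. By Proposition \ref{Co} and the limit argument above, $\Psi(t,P')\Psi(t,P)^{-1}$ extends across $\ell_k$ for all $P,P'$, with locally uniform bounds.

The first row of this matrix consists of two solutions of the heat equation in the variable $P'$. Their derivatives at $P'=P$ are thus holomorphic across $\ell_k$ too. So every $\pa_x^m\psi_j(t,P)$ is a combination of $\psi_j(t,P)$ and $\pa_x\psi_j(t,P)$, with holomorphic coefficients independent of $j$. The equation $\psi_t=B\psi$ becomes
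\[
\pa_t\Psi(t,P)=\mathcal B(t;E)\,\Psi(t,P),
\]
where $\mathcal B$ is locally bounded and holomorphic across $\ell_k$. Solving this linear differential equation gives (2).
\end{proof}

\subsection{Boundary values}
We introduce the cross ratio of $v_1,v_2$ and the projection onto $V_1$ along $V_2$:
\[
\cA:=\frac{|v_1-v_2|^2}{4\im v_1\,|\im v_2|}\ge1,\qquad\Pi:=\frac{V_1\,(-v_2,\ 1)}{v_1-v_2}.
\]
Note that
\be\label{two}
\frac{|v_1-v_2|}{4\cA}\le|\im v_j|\le|v_1-v_2|,\qquad j=1,2.
\ee
The logarithm of a Herglotz function has bounded imaginary part. Hence, if Herglotz functions $f_n$ converge to a nonzero limit, $\log|f_n|$ is bounded in $L^2$ of harmonic measure.

\begin{prop}\label{Sz}
Let $u\in L^2(X)$. For almost every $P$, the following hold.
\begin{enumerate}
\item For every $k$, $\log|\im v_j(P;\cdot)|$, $j=1,2$, and $\log\cA$ are locally integrable on $\ell_k\setminus([0,\infty)\cup i\Z)$.
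\item For $k=0$, $\Pi(P;\cdot)$ continues meromorphically from $S_0$ across $(0,\infty)$, where it is real. Its poles there are simple, and of the form $\ka^2$ with $\ka\in\Sigma(u)$.
\end{enumerate}
\end{prop}

\begin{proof}
1. Let $D$ be a small disc centered at a point of the set in (1), and let $I=D\cap\ell_k$. We shrink $D$ when needed. Take $\si_0,\si_2$ as in the proof of Proposition \ref{Co}, and $\si_1=\frac12\re(\la_1+\la_2)$. Let $K_i$ be the Hilbert--Schmidt operator $f\mapsto g_{\si_i}*(uf)$, and put
\[
\tau_i:=\det\nolimits_2(1-K_i),\qquad h:=\log\Big|\frac{\tau_1^2}{\tau_0\tau_2}\Big|.
\]
The determinants are continuous in $u$. They depend on $\si_i$ only through the gap between the real parts of the roots in which it lies. For $u\in C_c^\infty$ this is seen by conjugating with an exponential, and the general case follows by continuity. So $\tau_0,\tau_2$ are holomorphic in $D$, and all three continue holomorphically from $D\cap S_k$ to $S_k$. By \eqref{small} and reflection, they tend to $1$ as $\re E\to-\infty$.

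\smallskip
2. Let $u\in C_c^\infty$. By Lemma \ref{St}, $\tau_0\tau_2\ne0$ in $D$ and $\tau_1\ne0$ in $D\cap S_k$. We claim that $h$ is smooth up to $I$, and that
\be\label{hA}
h=\log\cA\quad\hbox{on }I.
\ee
When $\si$ passes $\re\nu$, $G_\si$ changes by the rank one kernel $-e_\nu/(4\pi\nu)$. With \eqref{a}, this gives
\[
\frac{\tau_1}{\tau_0}=a_2\exp\Big(-\frac{\int u}{4\pi\la_2}\Big),\qquad
\frac{\tau_2}{\tau_1}=a_1\exp\Big(-\frac{\int u}{4\pi\la_1}\Big).
\]
On $I$ we have $\la_2=\bar\la_1$, so the two exponentials have the same modulus.

For elements of $\cN(\si_0,\si_2)$, let $(c_{ij})$ be the matrix which sends the coefficients of $(e_{\la_1},e_{\la_2})$ at $+\infty$ to those at $-\infty$. It is holomorphic and invertible in $D$. At $+\infty$, $\psi_2$ has coefficients $(0,1)$, and $\psi_1$ has coefficients $(1,r)$ with $r=-c_{21}/c_{22}$. Hence $a_2=c_{22}$ and $a_1=\det(c_{ij})/c_{22}$.

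On $I$, conjugation symmetry gives $\det(c_{ij})=|c_{22}|^2-|c_{21}|^2$ and $c_{22}\psi_1=c_{22}\bar\psi_2-c_{21}\psi_2$. Since $\im v_1\ge0$, the determinant is positive. Computing the Wronskians of $\psi_1=\bar\psi_2+r\psi_2$, $\psi_2$ and their conjugates, we find
\[
\cA=(1-|r|^2)^{-1}=|a_2/a_1|.
\]
This proves the claim.

\smallskip
3. Let $u_n\to u$ in $L^2(X)$, with $u_n\in C_c^\infty$. By Hurwitz's theorem, the limiting determinants have no zeros either. So $h_n$ is harmonic and locally bounded in $D\cap S_k$, uniformly in $n$. The inequality $\log|\det_2(1-K)|\le\frac12\|K\|_{HS}^2$ and \eqref{g} give $h_n\le C/d$. Harnack's inequality for $2C/s-h_n$ in $\{d>s/2\}$ then gives $|h_n|\le C/s^2$ on $\{d=s\}$.

Write $E=\alpha+i(\frac k2+s)$, and let $\zeta(\alpha)\ge0$ be a test function on $I$. Apply Green's formula to $h_n$ and to $s\zeta-s^3\zeta''/6$, cut off in $s$. The Laplacian of the latter function is $O(s^3)$. With \eqref{hA}, we obtain $\int_I\zeta\log\cA_n\le C$.

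Take a subsequence and a point $P$ as in Proposition \ref{We}(2). By \eqref{two}, $\int_I\log^-|\im v_{j,n}|\le C$ on a smaller $I$. To pass to the limit, map $S_k$ onto the unit disc, and let $\varpi$ be the harmonic measure of the complement of $I$. By Jensen's inequality, $\log^-(|\im v_{j,n}|+\varpi)$ is at most the Poisson integral of $1_I\log^-|\im v_{j,n}|$. Its means over concentric circles are therefore uniformly bounded. Let $n\to\infty$, and then use Fatou's lemma as the radius tends to $1$. This gives $\log^-|\im v_j|\in L^1(I)$, and (1) follows from \eqref{two}.

\smallskip
4. The entries of $\Pi$ are linear combinations of constants and of the Herglotz functions
\be\label{WM}
\frac{(c+c'v_1)(c+c'v_2)}{v_2-v_1},\qquad c,c'\in\R.
\ee
Consider a compact interval of $(0,\infty)$ without eigenvalues of $-L_u$. For large $n$ it contains no eigenvalue of $-L_{u_n}$. For the potential $u_n$, the functions $\psi_1=(1-G_0u_n)^{-1}e_{\sqrt E}$ and $\psi_2=(1-G_{\si_0}u_n)^{-1}e_{-\sqrt E}$ are then holomorphic near each point of the interval. They are real on it and form a basis of $\cN(\si_0,\si_2)$, so their Wronskian does not vanish. Thus $\Pi_n$ is holomorphic there, and real on the interval.

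Since $|\Pi_n|\le C/d$, (F2) gives the same properties for $\Pi$. The remaining singularities are isolated, so they are at most simple poles of the Herglotz functions \eqref{WM}.
\end{proof}

\section{Limit profiles}\label{S4}

The goal of this section is the following result.

\begin{prop}[Classification of the limit profiles]\label{LP}
Let $u$ be an $L^2$ solution of \eqref{KP}. Suppose that $t_n\to+\infty$ and $u(t_n,\cdot+a_n)\wto\phi\ne0$. Then $\phi$ is a translate of $Q_\ka$ for some $\ka\in\Sigma(u_0)$, and $a_n/t_n\to4\ka^2$.
\end{prop}

We may pass to subsequences. Put $s_n=t_n+|a_n|$, and assume that $(a_n,t_n)/s_n\to(p,q)\neq(0,0)$. For almost every choice of $P_0$ and $P$, the results of Section \ref{S3} apply to
\[
v^0:=v(0,P_0;\cdot),\qquad v^n:=v(t_n,P+(a_n,0);\cdot),\qquad v^\infty:=v_\phi(P;\cdot),
\]
and $v^n\to v^\infty$ locally uniformly in $S$. Let $T_n$ be the transfer matrix between the points defining $v^0$ and $v^n$, and let $\theta^n$ be the increment of $\theta$. With $\Phi(\la):=\re(p\la-4q\la^3)$, Proposition \ref{Ti} gives
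\be\label{Tn}
T_nV_j^0=e^{\theta_j^n}V_j^n,\qquad|\theta_j^n|\le Cs_nd^{-3},\qquad s_n^{-1}\re\theta_j^n\to\Phi(\la_j).
\ee

\begin{lem}[The limit is reflectionless]\label{RL}
For every $k$, $v_1^\infty=\overline{v_2^\infty}$ almost everywhere on $\ell_k\setminus[0,\infty)$.
\end{lem}

\begin{proof}
Let $E_0\in\ell_k\setminus([0,\infty)\cup i\Z)$ satisfy $p+12|E_0|q\ne0$. This excludes only finitely many points of $\ell_k\setminus[0,\infty)$. Let $D$ be a small disc centered at $E_0$, $\Omega=D\cap S_k$ and $I=D\cap\ell_k$. We use the Hardy and Smirnov classes of $\Omega$; see \cite{Ga}.

\smallskip
1. \emph{Normalization.} By Proposition \ref{Sz}, $\im v_1^0>0$ almost everywhere on $I$. The real matrix $T_n$ sends $v_1^0$ to $v_1^n$, so $\det T_n>0$ on $I$. Divide $T_n$ by $\sqrt{\det T_n}$, and write $T_nV_j^0=A_j^nV_j^n$. Then
\be\label{AA}
A_1^nA_2^n=\frac{v_1^0-v_2^0}{v_1^n-v_2^n}\ \hbox{ in }\Omega,\qquad|A_j^n|^2=\frac{\im v_j^0}{\im v_j^n}\ \hbox{ on }I.
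\ee
On $I$ the cross ratio $\cA$ does not depend on $n$, because it is invariant under real M\"obius maps. By \eqref{two} and Proposition \ref{Sz}, $\log|A_1^n|$ is bounded in $L^1(I)$. Moreover,
\[
A_1^n=(T_n)_{11}+(T_n)_{12}v_1^0,\qquad 1/A_1^n=(T_n)_{22}-(T_n)_{12}v_1^n.
\]
Both functions are in the Smirnov class, so $A_1^n$ is outer in $\Omega$.

\smallskip
2. \emph{The oscillating factor.} Let $O_n$ be an outer function with modulus $|A_1^n|$ on $I$ and $1$ on the rest of $\partial\Omega$. Then $|\log|O_n||\le C/d$, and we may assume that $O_n$ converges to a function $O$ without zeros.

Put $\Theta_n:=O_n/A_1^n$. The function $\log|\Theta_n|$ is the Poisson integral of data vanishing on $I$, so it has an odd harmonic extension to $D$. By \eqref{Tn} and \eqref{AA}, $s_n^{-1}\log|\Theta_n|$ is $O(d^{-3})$ and converges off $I$ to $-\gamma$, where $\gamma:=\frac12(\Phi(\la_1)-\Phi(\la_2))$. By (F2), the convergence holds in $C^1_{loc}(D)$. A direct computation gives
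\[
\frac{\pa\gamma}{\pa\im E}=\frac{\im\la}{2|E|}\,(p+12|E|q)\quad\hbox{on }I.
\]
We may assume that this is positive at $E_0$. Otherwise we replace $(v_1,v_2)$ by $(-v_2,-v_1)$, which exchanges $A_1^n$ and $A_2^n$. Hence, on a smaller concentric half-disc $\Omega'$ and for large $n$,
\be\label{Th}
|\Theta_n|\le1,\qquad\Theta_n\to0\ \hbox{ pointwise}.
\ee

3. \emph{Bounds in $H^2$.} Define
\[
h_1^n:=\Theta_nA_1^nV_1^n=O_nV_1^n,\qquad
h_2^n:=\Theta_n^{-1}A_2^nV_2^n=\frac{v_1^0-v_2^0}{(v_1^n-v_2^n)O_n}\,V_2^n.
\]
These functions are in the Smirnov class, and $\log^+|h_j^n|$ is bounded in $L^1$ of harmonic measure on $\pa\Omega$. In $\Omega$ they converge to limits $h_j$, and $h_j$ is the product of $V_j^\infty$ and a scalar function without zeros.

The Herglotz functions $m^n:=(1+v_1^nv_2^n)/(v_2^n-v_1^n)$ converge, so $\int_I\im m^n\le C$. Also
\[
\im m^n=\frac{\im v_1^n\,(1+|v_2^n|^2)+|\im v_2^n|\,(1+|v_1^n|^2)}{|v_1^n-v_2^n|^2}.
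\]
With \eqref{AA}, this gives $|h_j^n|^2\le4\cA\,|\im v_j^0|\,\im m^n$ on $I$. Let $W$ be an outer function with $|W|^{-2}=\cA\,(1+|v_1^0-v_2^0|)$ on $I$, and $|W|=1$ on the rest of $\pa\Omega$. It exists by Proposition \ref{Sz}. Then $Wh_j^n$ is bounded in $L^2(I)$.

Estimate $\log|Wh_j^n|$ by its Poisson integral. At points of $\Omega'$, the circular part of $\pa\Omega$ contributes at most a constant. By Jensen's inequality, $|Wh_j^n|^2$ is therefore bounded in $\Omega'$ by $C$ times the Poisson integral of $1+1_I|Wh_j^n|^2$. So $Wh_j^n$ is bounded in $H^2(\Omega')$. By pointwise convergence and \eqref{Th},
\be\label{wk}
Wh_j^n\wto Wh_j,\qquad\Theta_n^2Wh_2^n\wto0\qquad\hbox{in }H^2(\Omega').
\ee

4. \emph{Passing to the limit.} On $I$ we have $\overline{V_2^0}=cV_1^0+(1-c)V_2^0$, where $c=(\overline{v_2^0}-v_2^0)/(v_1^0-v_2^0)$ satisfies $|c|\le2$. Apply the real matrix $T_n$ and multiply by $W\Theta_n$. Since $|\Theta_n|=1$ on $I$,
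\[
\frac W{\overline W}\,\overline{Wh_2^n}=c\,Wh_1^n+(1-c)\,\Theta_n^2Wh_2^n.
\]
The coefficients are bounded and independent of $n$. So \eqref{wk} gives $\overline{h_2}=ch_1$ almost everywhere near $E_0$. Since $h_2\ne0$ almost everywhere, $\overline{V_2^\infty}$ and $V_1^\infty$ are parallel, and hence equal.
\end{proof}

\begin{lem}[At most one eigenvalue]\label{One}
For $k=0$, $\Pi^\infty$ continues meromorphically across $(0,\infty)$, where it is real. It can have a pole at $\ka^2>0$ only if $\ka\in\Sigma(u_0)$ and $p=4\ka^2q$.
\end{lem}

\begin{proof}
We have $\Pi^n=T_n\Pi^0T_n^{-1}$, so $\Pi^n$ has the same simple poles as $\Pi^0$. Also $|\Pi^n|\le C/d$. By (F2), $\Pi^\infty$ continues meromorphically, and its residues are the limits of those of $\Pi^n$.

Let $Z\ne0$ be the residue of $\Pi^0$ at $\ka^2$, so that $\ka\in\Sigma(u_0)$. Since $\Pi^0$ is a projection, $Z^2=0$, and $Z$ has rank one. Suppose that $\Phi(\ka)>0$. In $S_0$,
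\[
T_n(1-\Pi^0)=e^{\theta_2^n}\frac{V_2^n\,(v_1^0,-1)}{v_1^0-v_2^0},\qquad
\Pi^0T_n^{-1}=e^{-\theta_1^n}\frac{V_1^0\,(-v_2^n,1)}{v_1^n-v_2^n}.
\]
Let $F_n$ be either matrix multiplied by $E-\ka^2$. It is holomorphic near $\ka^2$ and real on the axis. By \eqref{Tn} and (F2), the subharmonic functions $s_n^{-1}\log|F_n|$ are bounded above near $\ka^2$. Since $\la_2=-\la_1$, their upper limit is negative at the non-real points of a small circle around $\ka^2$. The sub-mean inequality and Fatou's lemma give $F_n(\ka^2)\to0$.

Thus $T_nZ\to0$ and $ZT_n^{-1}\to0$. As $Z$ has rank one, $T_nZT_n^{-1}\to0$. If $\Phi(\ka)<0$, the same argument applies to $T_n\Pi^0$ and $(1-\Pi^0)T_n^{-1}$. So a pole survives only if $\Phi(\ka)=\ka(p-4\ka^2q)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{LP}]
In this proof, $\theta$, $v$ and $\Pi$ refer to $\phi$.

\smallskip
1. \emph{The function $v$ is rational in $\la$.} By Lemma \ref{RL}, the bounded harmonic function $\arg(v_1-v_2)$ equals $\pi/2$ almost everywhere on $\ell_k\setminus[0,\infty)$. So $v_1-v_2$ continues analytically across this set. Since $|\im v_j|\le\im(v_1-v_2)$, the $v_j$ are locally in $H^2$. Morera's theorem then shows that $v$ is holomorphic across $\ell_k\setminus[0,\infty)$. Thus $v(P;\cdot)$ is a Herglotz function of $\la\in\C_+$. We extend it by $v(\bar\la)=\overline{v(\la)}$.

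For $k=0$ we now have $v_1=v(\sqrt E)$ and $v_2=v(-\sqrt E)$. By Lemma \ref{One}, $\Pi_{12}=1/(v_1-v_2)$ has at most one pole in $(0,\infty)$. It is real and strictly monotone on each side of the pole, so it has at most two zeros there. Hence $v_1-v_2$ is real analytic on $(0,\infty)$ outside a finite set. Using $|\im v_j|\le\im(v_1-v_2)$ again, we see that the measure representing $v$ has finite support. So $v$ is rational, and $v=\la+O(1)$ at infinity by Proposition \ref{We}(3).

\smallskip
2. \emph{The profile is independent of $y$.} For almost every $(x,y,y')$, put $P=(x,y)$, $P'=(x,y')$ and
\[
\beta(\la):=\exp\big(\theta(P')-\theta(P)-\la^2(y'-y)\big).
\]
Schwarz's lemma in $\C_+$ gives $|v(\cdot;\la)|\le C|v(\cdot;\la_*)|(1+|\la|^2)/\im\la$, for a fixed $\la_*$. By $\theta_x=v$ and \eqref{av}, $\log\beta$ is holomorphic in $\C_+$ and
\be\label{gr}
|\log\beta|\le C(1+|\la|)^4(\im\la)^{-2}.
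\ee
Consequently the matrix $T:=e^{-E(y'-y)}\Psi(P')\Psi(P)^{-1}$, formed with $k=0$, is holomorphic for $E\in\C_+$. By Proposition \ref{Ti}(2) and reflection, it is entire. The identity
\[
\beta(\la)=T_{11}(\la^2)+T_{12}(\la^2)\,v(P;\la)
\]
extends $\beta$ to a meromorphic function on $\C$, real on $\R$, with finitely many poles. Exchanging $P$ and $P'$, we see that it has finitely many zeros.

Write $\beta=Re^g$, with $R$ rational and $g$ entire. By \eqref{gr} and (F2) on unit discs, $\re g\le C(1+|\la|)^4$, so $g$ is a polynomial. By Proposition \ref{We}(3), $\log\beta\to0$ along a curve going to infinity. So $g$ is constant, $\beta$ is rational and $\beta(\infty)=1$. The entire function
\[
T_{12}(\la^2)=\frac{\beta(\la)-\beta(-\la)}{v(P;\la)-v(P;-\la)}
\]
tends to zero at infinity, and therefore vanishes. Then $\beta$ is entire, so $\beta\equiv1$. This means that $\theta_y=E$. By \eqref{Ric}, $\phi$ does not depend on $y$.

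\smallskip
3. \emph{Identification.} For $E\in S_0$, Proposition \ref{Ti}(1) shows that $\psi_1$ decays exponentially as $x\to-\infty$, and $\psi_2$ as $x\to+\infty$. So $v_1,v_2$ are, up to sign, the Weyl functions of $-\pa_x^2-\phi$ at the point $x$ and energy $-E$. For locally integrable potentials, the Weyl functions satisfy $v=\la+o(1)$ as $E\to\infty$ along non-real rays. They also determine the potential, by the Borg--Marchenko theorem. See \cite{GS} for both facts. Hence there are $c_i>0$ and distinct real $b_i$ such that
\[
v=\la+\sum_i\frac{c_i}{b_i-\la},\qquad v_1-v_2=2\sqrt E\,\Big(1+\sum_i\frac{c_i}{b_i^2-E}\Big).
\]
The last bracket has one zero to the right of each of its poles, and each zero is a pole of $\Pi_{12}$. If $b_i=-b_j\ne0$, then $\Pi_{21}=-v_1v_2/(v_1-v_2)$ has an additional pole at $b_i^2$. By Lemma \ref{One}, the sum has at most one term. It is not empty, because $\phi\ne0$.

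So $v=\la+(\ka^2-b^2)/(b-\la)$ with $|b|<\ka$, and $\ka^2$ is a pole of $\Pi$. This is the logarithmic derivative of the Weyl solution $e^{\la s}(\la-\ka\tanh\ka s)$ of $Q_\ka$, at the point where $\ka\tanh\ka s=b$. Therefore $\phi$ is a translate of $Q_\ka$. By Lemma \ref{One}, $\ka\in\Sigma(u_0)$ and $p=4\ka^2q$, that is, $a_n/t_n\to4\ka^2$.
\end{proof}

\section{Proof of the Main Theorems}\label{S5}

\subsection{Proof of Theorem \ref{T1}}
The assertions on $\Sigma(u_0)$ follow from Proposition \ref{Sp}. We write $Q_j=Q_{\ka_j}$ and $[g]:=\|(1-\Delta)^{-1}g\|_\infty$. The kernel of $(1-\Delta)^{-1}$ lies in $L^2(X)$, so $[g]\le C\|g\|$.

\medskip
1. {\bf Each eigenvalue carries a soliton.} Fix $j$, and let $t_n\to\infty$. Since $\ka_j\in\Sigma(u(t_n))$, Lemma \ref{CC} gives a weak limit of translates whose set $\Sigma$ contains $\ka_j$. By Proposition \ref{LP}, it is a translate of $Q_j$. The weak topology is metrizable on bounded sets, so we can choose $x_j(t)$ such that
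\be\label{xj}
u(t,\cdot+x_j(t))\wto Q_j,\qquad x_j(t)/t\to4\ka_j^2.
\ee

2. {\bf It carries only one.} We claim that $u(t_n,\cdot+a_n)\wto Q_j$ implies $a_n-x_j(t_n)\to0$. Otherwise we may assume that $|a_n-x_j(t_n)|\to\infty$. Put $L_n=L_{u(t_n)}$.

The resolvents $(L_n+E)^{-1}$ are uniformly bounded on a small circle around $\ka_j^2$. If they were not, Lemma \ref{CC} would give a limit profile with an eigenvalue on the circle, contrary to Proposition \ref{LP}. By Proposition \ref{Sp}, the corresponding Riesz projections $P_n$ have rank one.

Let $f=1/\cosh(\ka_jx)$, $w_n=u(t_n,\cdot+a_n)$ and $f_n=(L_0+\ka_j^2)^{-1}(w_nf)$. The map $w\mapsto(L_0+\ka_j^2)^{-1}(wf)$ is compact on $L^2(X)$, and it sends $Q_j$ to $f$. So $f_n\to f$ in $L^2$. As $f_n$ is bounded in $H$, it also converges in $L^\infty$. Hence
\[
(L_{w_n}+\ka_j^2)f_n=w_n(f-f_n)\to0\quad\hbox{in }L^2(X).
\]
The resolvent bound now gives $(1-P_n)f(\cdot-a_n)\to0$. In the same way, $(1-P_n)f(\cdot-x_j(t_n))\to0$. These two translates of $f$ are asymptotically orthogonal, which is impossible for projections of rank one.

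We can now make $x_j$ regular. The function $F(t,a)=\int_Xu(t)Q_j'(x-a)$ is $C^1$, with
\be\label{mod}
F_a=-\int_XuQ_j''(x-a),\qquad F_t=\int_X\big(uQ_j''''(x-a)+3u^2Q_j''(x-a)\big).
\ee
By \eqref{xj}, for large $t$ it has a unique zero near $x_j(t)$, at distance $o(1)$, and $F_a>0$ there. We take this zero as the new $x_j(t)$. By the claim, it coincides locally with the branch given by the implicit function theorem. So $x_j$ is $C^1$ for large $t$, and we extend it to a $C^1$ function on $\R$.

\medskip
3. {\bf Weak dispersion.} For finite $J\le N$, let $R_J=\sum_{j\le J}Q_j(\cdot-x_j(t))$ and $z_J=u-R_J$. By Proposition \ref{LP} and Step 2, any weak limit of translates of $z_J(t_n)$ is zero or a translate of some $Q_i$ with $i>J$. Therefore
\be\label{zJ}
\lim_{J\to N}\limsup_{t\to\infty}\,[z_J(t)]=0.
\ee
When $N$ is finite, $J\to N$ means $J=N$. The solitons separate, so we can let $N(t)$ increase to $N$ so slowly that
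\[
\sum_{i\ne j\le N(t)}\int_XQ_i(x-x_i(t))\,Q_j(x-x_j(t))\to0.
\]
Then
\be\label{tail}
\limsup_{t\to\infty}\|z(t)-z_J(t)\|^2\le\sum_{j>J}\|Q_j\|^2.
\ee
This proves the first limit in \eqref{D}. It also proves (3), since $\|z_J\|^2\to\|u_0\|^2-\sum_{j\le J}\|Q_j\|^2$ by \eqref{xj}.

\medskip
4. {\bf Local estimates.} If $f_y=F_x$, put $\cE(f)=f^2+f_x^2+F^2$. The functions with $\int_{|x|<2}\cE(f)\le1$ form a precompact subset of $L^4(|x|<1)$. Indeed, after a cutoff they are bounded in $L^2_yH^1_x\cap H^1_yH^{-1}_x$, which embeds into $L^6$, and locally compactly into $L^2$. Let $\rho(x)>0$ satisfy $|\rho'|\le\rho$. Compactness and summation over unit boxes give, for every $\delta>0$,
\begin{align}
\int|g|f^2\rho&\le\|g\|\int(\delta\,\cE(f)+C_\delta f^2)\rho,\label{e1}\\
\Big|\int gf^2\rho\Big|&\le(\delta\|g\|+C_\delta[g])\int\cE(f)\rho,\label{e2}\\
\int_{|x-a|<1}f^2&\le\delta\int_{|x-a|<2}\cE(f)+C_\delta[f]^2.\label{e3}
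\end{align}
For \eqref{e2}, on each box we approximate the normalized functions $f^2\rho$ in $L^2$ by finitely many test functions $\varphi$, and use $|\int g\varphi|\le C_\varphi[g]$.

Smooth solutions satisfy, for a bounded weight $w(x)$ with $w'=\rho$,
\be\label{mass}
\frac d{dt}\int u^2w=\mathcal J_\rho(u)+\int u^2\rho'',\qquad\mathcal J_\rho(u):=\int(4u^3-3u_x^2-3U^2)\rho.
\ee
By \eqref{e1},
\be\label{crude}
\mathcal J_\rho(u)\le-\int\cE(u)\rho+C\sup\rho,
\ee
where $C$ depends only on a bound for the mass. Taking $w=\tanh((x-a)/2)$, we get $\int_t^{t+1}\int_{|x-a|<2}\cE(u)\le C$.

Now apply \eqref{e3} to $\tilde u-R_J$, where $\tilde u$ runs through smooth solutions approximating $u$. Since $\limsup_t\|R_J\|_{H^1}$ is bounded independently of $J$,
\[
\limsup_{t\to\infty}\sup_a\int_t^{t+1}\|z_J\|^2_{L^2(|x-a|<1)}\le C\delta+C_\delta\limsup_{t\to\infty}[z_J]^2.
\]
With \eqref{zJ} and \eqref{tail}, this proves the second limit in \eqref{D}.

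\medskip
5. {\bf Strong convergence.} Fix $\ep,K>0$. Let $\chi(s)=\frac12(1+\tanh K(s-\ep))$, and $\rho(x)=\chi'(x/T)$ with $T$ large. We claim that for each $\delta>0$ and each $J$ close enough to $N$, there is $t_0$ with the following property. If $t,T\ge t_0$, and $f$ is the value of a smooth solution with $\|f-u(t)\|\le1/t_0$, then
\be\label{flux}
\mathcal J_\rho(f)\le\sum_{j\le J}4\ka_j^2\|Q_j\|^2\chi'(x_j(t)/T)+\delta.
\ee
To see this, write $f=R_J+g$ and $F=\pa_x^{-1}f_y$. Then
\[
\mathcal J_\rho(f)=\mathcal J_\rho(R_J)+\int g\big(12R_J^2\rho+6(\rho\,\pa_xR_J)_x\big)+\int(12R_Jg^2+4g^3-3g_x^2-3F^2)\rho.
\]
Since $\int(4Q_j^3-3Q_j'^2)=4\ka_j^2\|Q_j\|^2$, the first term equals the sum in \eqref{flux}, up to $o(1)$ as $t_0\to\infty$. The second term is $o(1)$ by \eqref{xj}.

For the third term, fix $\delta'>0$. For large $t$, $R_J$ is bounded, and $R_J\le\delta'$ outside $C_{\delta'}$ unit boxes, with constants independent of $J$. Use \eqref{e3} on these boxes, and \eqref{e2} for $g^3$. This gives
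\[
\int(12R_Jg^2+4g^3)\rho\le(C\delta'+C_{\delta'}[g])\int\cE(g)\rho+C_{\delta'}[g]^2.
\]
Choose $\delta'$ small, and then make $[g]$ small by \eqref{zJ}. The derivative terms are absorbed, and the rest is at most $\delta/2$. This proves \eqref{flux}.

Integrate \eqref{mass} over $[0,T]$, with the weight $\chi(x/T)$, for smooth solutions approximating $u$. Use \eqref{crude} on $[0,t_0]$ and \eqref{flux} on $[t_0,T]$. Since $x_j(t)/t\to4\ka_j^2$, we obtain, as $T\to\infty$,
\[
\int u(T)^2\chi(x/T)\le\chi(0)\|u_0\|^2+\sum_{j\le J}\|Q_j\|^2\chi(4\ka_j^2)+\delta+o(1).
\]
By \eqref{xj}, the left side equals
\[
\int z_J(T)^2\chi(x/T)+\sum_{j\le J}\|Q_j\|^2\chi(4\ka_j^2)+o(1).
\]
Let $J\to N$, using \eqref{tail}, and then $\delta\to0$. As $\chi\ge\frac12$ on $[\ep,\infty)$,
\[
\limsup_{T\to\infty}\|z(T)\|^2_{L^2(x>\ep T)}\le2\chi(0)\|u_0\|^2.
\]
Letting $K\to\infty$ proves \eqref{Ri}.

In particular, the convergence in \eqref{xj} is strong in $L^2_{loc}$. From \eqref{mod} and $Q_j''+3Q_j^2=4\ka_j^2Q_j$, we conclude that $x_j'=-F_t/F_a\to4\ka_j^2$. \qed

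\subsection{Proof of Theorem \ref{T2}}
1. For $q\in\cM$, the operator $L_q$ is normal, and its spectrum does not depend on $q$. The set $\cM$ is bounded in $L^2(X)$. So $(L_q+E)^{-1}:L^2\to L^\infty$ is bounded uniformly in $q$, for $E$ in compact subsets of the resolvent set. By a Neumann series and Proposition \ref{Sp}, as $\delta\to0$ the $N$ largest elements of $\Sigma(u_0)$ tend to $\ka_1^0,\dots,\ka_N^0$, and the others tend to zero. For small $\delta$, all the other solitons in Theorem \ref{T1} have speed less than $\ep/2$. Then (2) follows from \eqref{Ri} and \eqref{tail}.

\smallskip
2. Suppose that (1) fails. Then there are solutions $u_n$ and times $t_n$ such that $\operatorname{dist}(u_n(0),\cM)\to0$, while $\phi_n:=u_n(t_n)$ stays away from $\cM$. By the conservation laws, $\|\phi_n\|^2\to\sum_j\|Q_{\ka_j^0}\|^2$, and $\Sigma(\phi_n)$ contains points converging to each $\ka_j^0$. By Lemma \ref{CC}, there are $a_n^j$ such that, along a subsequence, $\phi_n(\cdot+a_n^j)$ has a weak limit whose set $\Sigma$ contains $\ka_j^0$.

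After a further extraction, we can split $\{1,\dots,N\}$ into classes so that $a_n^i-a_n^j$ converges within each class and diverges between classes. For each class $c$, choose one of its sequences $a_n^c$, with weak limit $\phi^c$. Then
\[
\|\phi_n\|^2=\sum_c\|\phi^c\|^2+\Big\|\phi_n-\sum_c\phi^c(\cdot-a_n^c)\Big\|^2+o(1).
\]
By Proposition \ref{Sp}, $\|\phi^c\|^2\ge\sum_{j\in c}\|Q_{\ka_j^0}\|^2$. So equality holds for every $c$, and the remainder tends to zero. By the same proposition, $\phi^c$ is a multi-soliton with parameters $(\ka_j^0)_{j\in c}$.

Finally, Killip and Vi\c san \cite[\S3]{KV} proved that a sum of multi-solitons with disjoint sets of parameters and diverging mutual distances is within $o(1)$ in $L^2(\R)$ of a multi-soliton with the union of these parameters. Hence $\operatorname{dist}(\phi_n,\cM)\to0$, a contradiction. \qed

\section{Final remarks}

\noindent{\bf 1. There are no other coherent structures.} Suppose that the forward orbit of $u$ is precompact in $L^2(X)$, up to translations. By Proposition \ref{LP}, either $u=0$, or $\|u_0\|=\|Q_\ka\|$ for some $\ka\in\Sigma(u_0)$. In the second case $u$ is a KdV soliton, by Proposition \ref{Sp}(2). So \eqref{KP} has no breathers, and no other traveling waves in $L^2(X)$, at any speed.

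\medskip
\noindent{\bf 2. The radiation.} In the region $x<\ep t$, Theorem \ref{T1} gives weak decay at every time, and strong local decay after averaging over unit time intervals. We have not proved strong local decay at every time there, nor an asymptotic formula for $z$.

\appendix
\section{Proof of \eqref{small}}\label{App}

Let $E=-r+i\beta$ with $r\ge1$, and let $\nu^2=E+i\eta$, $\eta\in\Z$. Constants depend only on the compact subset of $\R\setminus\frac12\Z$ containing $\beta$. We have $|\nu|\approx(r+|\eta|)^{1/2}$ and $|\re\nu|=F(|\beta+\eta|)$, where $F(s):=\re\sqrt{-r+is}$. Moreover $F(0)=0$, and for $s>0$,
\[
F'(s)=\frac{\im\sqrt{-r+is}}{2\,|-r+is|}\ge c\,(r+s)^{-1/2}.
\]
Since $2\beta\notin\Z$, we have $\big||\beta+\eta|-|\beta|\big|\ge c(1+|\eta|)$ for $\eta\ne0$. For $\nu=-\la$, $|\re\nu-\re\la|=2F(|\beta|)$. Thus every root $\nu\ne\la$ satisfies
\[
|\re\nu-\re\la|\ge c\,\frac{1+|\eta|}{(r+|\eta|)^{1/2}}\ge c\,r^{-1/2}.
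\]
Take $\delta=\frac c2r^{-1/2}$. By \eqref{g},
\[
\|g_{\si_\pm}\|^2\le\frac C{r\delta}+C\sum_{\eta\in\Z}\frac1{(1+|\eta|)(r+|\eta|)^{1/2}},
\]
which tends to zero as $r\to\infty$, by dominated convergence.

\end{document}
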